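# The Shub–Smale square root law is universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $n$ random forms of degree $d\ge2$ in $n+1$ real variables, with Kostlan weights and i.i.d. coefficients of mean $0$ and variance $1$. For Gaussian coefficients, the expected number of real projective solutions is $d^{n/2}$, the square root of the Bézout number. We prove that for fixed $d$ and every subgaussian coefficient distribution, including random signs, the number of real solutions is $(1+o(1))d^{n/2}$ with probability tending to $1$ as $n\to\infty$.

The proof adapts the rounding trick used by Jain for the least singular value. We round arithmetically structured approximate solutions to integer vectors and eliminate them by counting. On the remaining points, a smoothed Kac–Rice formula can be evaluated at a superexponentially small scale.

## 1 Introduction

Let $\xi$ be a real random variable with mean $0$ and variance $1$, and fix an integer $d\ge 2$. The *Kostlan–Shub–Smale system* $f=(f_1,\dots,f_n)$ with coefficient distribution $\xi$ is
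$$f_i(x):=\sum_{|m|=d}\xi_{i,m}\binom dm^{1/2}x^m,\qquad x\in\mathbb R^{n+1}.$$
Here $m$ ranges over multi-indices and the $\xi_{i,m}$ are independent copies of $\xi$. Let $N$ be the number of solutions of $f=0$ in $\mathbb{RP}^n$.

A generic system has $d^n$ complex projective solutions. The *square root law* of Kostlan [9] and Shub and Smale [14] states that $\mathbb EN=d^{n/2}$ for Gaussian $\xi$; see also [1, 3]. In the Gaussian case, Wschebor [18] showed that $N/d^{n/2}\to1$ in probability as $n\to\infty$ for $d\ge3$, and Subag [15] proved concentration for a broad class of systems.

Is this law universal? For a single equation whose degree tends to infinity, the answer is known to be yes [2, 6, 16]. In high dimension, the closest work on other coefficient distributions concerns conditioning. Nguyen [11] used Littlewood–Offord theory to control multiple real roots of systems with subgaussian coefficients, and Ergür, Paouris and Rojas [4] estimated condition numbers for a broad family of distributions. To our knowledge, not even the exponential growth rate of $N$ has been determined for a discrete $\xi$.

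The difficulty is that the Kac–Rice formula requires $f(x)$ to have a density. Smoothing at scale $\varepsilon$ creates one, but then counts the solutions of $f=y$ for a small random $y$. Among exponentially many solutions some may be exponentially ill-conditioned, so $\varepsilon$ must be extremely small. At such scales the law of $f(x)$ depends on the arithmetic of $x$. We overcome this difficulty and prove the following.

**Theorem 1.1.** *Fix $d\ge2$ and a subgaussian random variable $\xi$ with mean $0$ and variance $1$. Then, as $n\to\infty$,*
$$N/d^{n/2}\longrightarrow1\quad\text{in probability.}$$
*More precisely, there is an event $\mathcal E$ of probability at least $1-e^{-cn}$, with $c=c(d,\xi)>0$, on which all real solutions are nondegenerate, and*
$$\mathbb E\big[\,|N/d^{n/2}-1|\,\mathbf 1_{\mathcal E}\big]\longrightarrow 0 .$$

**Remark 1.2.** (1) An exceptional event is unavoidable. For random signs and $n\ge2$, with positive probability all the $f_i$ equal one form which changes sign. Hence $\mathbb EN=\infty$.

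(2) The theorem gives an exact threshold for real solvability. With high probability $n$ equations have exponentially many real solutions, while $n+1$ equations have none (Remark 3.6).

(3) For $d=1$, the question reduces to the rank of a random matrix; see [17, 7] for the sharp singularity estimates. A linear form in $n$ random signs has atoms of size at least $2^{-n}$. We work far below this scale, which is possible because each $f_i$ has at least $n^2/2$ coefficients.

(4) We treat equal, fixed degrees and subgaussian coefficients only.

The main idea comes from Jain's work [8] on the least singular value. There, a near-kernel vector with small least common denominator (LCD, a notion due to Rudelson and Vershynin [12]) is rounded to an integer vector. The integer vectors are then eliminated by a union bound, using a counting theorem based on [5].

Here the coefficient vector of $f_i(x)$ is a symmetric tensor power of $x$. If a dilate of it is close to an integer point, then so is one of its slices. That slice is a multiple of $x$, has comparable relative error, and is polynomially shorter. Counting lattice points in a ball therefore gains a factor $n^{-cn}$, which is enough to work at the scale $\exp(-n\sqrt{\log n})$. The same rounding applies to pairs of solutions. This allows us to compare two moments with their Gaussian values by a multiplicative form of Lindeberg's replacement argument.

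**Organization:** Section 2 sets up the LCD and the anti-concentration and Kac–Rice estimates. Section 3 proves Theorem 1.1; its central step is Proposition 3.4. Appendix A contains the comparison with the Gaussian model, and Appendix B contains two determinant estimates.

**Notation:** We write $\mathbb S$ for the unit sphere of $\mathbb R^{n+1}$, $dx$ for its surface measure, $|\mathbb S|$ for its area, and $\sigma$ for the normalized measure. The Euclidean norm is $|\cdot|$. For $x\in\mathbb S$, $Df(x)$ is the restriction of the Jacobian $\nabla f(x)$ to $x^\perp$, and $J(x):=|\det Df(x)|$. A solution $x$ is *nondegenerate* if $J(x)\neq0$. The density of $N(0,\rho^2I)$, in any dimension, is $K_\rho$. Positive constants $C,c$ depend only on $d$ and $\xi$, and may change from line to line. Throughout, $n$ is large and
$$\varepsilon:=\exp(-n\sqrt{\log n}),\qquad \alpha:=n^{0.8}.$$

## 2 Tools and auxiliary results

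Put $a(x):=\big(\binom dm^{1/2}x^m\big)_{|m|=d}$. Then $f_i(x)=\langle(\xi_{i,m})_m,a(x)\rangle$ and $\langle a(x),a(y)\rangle=\langle x,y\rangle^d$. For a unit vector $\theta\perp x\in \mathbb S$, we have $|\partial_\theta a(x)|^2=d$.

### 2.1 Norms and sparse vectors

**Lemma 2.1.** *There is a constant $C_1$ such that the following event $\mathcal N$ has probability at least $1-d^{-3n}$:*
$$\|\nabla f(x)\|,\ \|\nabla^2f(x)\|\le C_1\sqrt n\quad(|x|\le1),\qquad \|\nabla f(x)\|_{HS}^2\le(1+n^{-0.2})dn^2\quad(x\in\mathbb S).$$

*Proof.* Write $f(x)=F(x,\dots,x)$ with $F$ symmetric and $d$-linear. For unit vectors $y,x_1,\dots,x_d$, the quantity $\langle y,F(x_1,\dots,x_d)\rangle$ is a linear form in the $\xi_{i,m}$. By Bessel's inequality, its coefficient vector has norm at most $1$. The subgaussian tail bound and a union bound over nets of mesh $1/(2d+2)$ give the first two estimates, with failure probability at most $d^{-4n}$ if $C_1$ is large.

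For fixed $x\in\mathbb S$, $\|\nabla f(x)\|_{HS}^2$ is a quadratic form in the $\xi_{i,m}$. Its matrix $Q$ is positive semidefinite, with $\|Q\|\le d^2$ and $\operatorname{tr}Q=nd(n+d)$. The Hanson–Wright inequality [13] bounds the probability of a deviation $t$ from the mean by $2\exp(-c\min\{t^2/\|Q\|_{HS}^2,\,t/\|Q\|\})$. For $t=n^{1.8}$ this is at most $2e^{-cn^{1.6}}$. Take a union bound over a $1/n$-net of $\mathbb S$. Moving to the nearest net point changes $\|\nabla f\|_{HS}$ by at most $C_1$. ∎

In the chart $u\mapsto\sqrt{1-|u|^2}\,x+u$, where $u\in x^\perp$ and $|u|\le1/2$, the second derivative of $f$ is at most $C\sqrt n$ on $\mathcal N$. The contraction principle therefore gives the following quantitative inverse function theorem.

**Lemma 2.2.** *Suppose $\mathcal N$ holds, $x\in\mathbb S$, and $s_{\min}(Df(x))\ge\eta$ with $0<\eta\le1$. Then $f$ is injective on $\mathbb S\cap B(x,c\eta/\sqrt n)$. Every $y$ with $|y-f(x)|\le c\eta^2/\sqrt n$ has a preimage in $\mathbb S$ within distance $C|y-f(x)|/\eta$ of $x$.*

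**Definition 2.3.** An index $j$ is *light* for $x\in\mathbb S$ if $|x_j|\le n^{-0.49}$, and *heavy* otherwise. Let $x^\flat$ be the restriction of $x$ to its light indices, and put $h(x):=|x-x^\flat|$. We call $x$ *flat* if $x=x^\flat$, and *spread* if $|x^\flat|\ge\beta_0$. The constant $\beta_0$ is fixed in the next lemma.

There are at most $n^{0.98}$ heavy indices. We will also use the standard cap bound
$$\sigma\{\|x\|_\infty\ge s\}\le2(n+1)e^{-ns^2/2}.\tag{2.1}$$
The next lemma is the compressible-vector argument of [10, 12].

**Lemma 2.4.** *If $\beta_0>0$ is a small enough constant, then with probability at least $1-e^{-cn}$ every $x\in\mathbb S$ with $|f(x)|\le1$ is spread.*

*Proof.* For fixed $z\in\mathbb S$, the Paley–Zygmund inequality gives $\Pr(|f_i(z)|\ge1/2)\ge c$. By the Chernoff bound, $|f(z)|\ge c\sqrt n$ with probability at least $1-e^{-cn}$. The unit vectors with at most $n^{0.98}$ nonzero coordinates have a $\beta_0$-net of size $e^{o(n)}$. Every vector which is not spread lies within $3\beta_0$ of this net. On $\mathcal N$, such a vector therefore satisfies $|f(x)|\ge(c-3C_1\beta_0)\sqrt n>1$. ∎

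### 2.2 The least common denominator

We treat points and pairs together. Let $\beta>0$ be the constant chosen in Lemma 3.8 below. Its choice uses only estimates about single points, and constants in statements about pairs may depend on it.

A tuple $X=(x_1,\dots,x_k)$ of points of $\mathbb S$ is *admissible* if one of the following holds:

- $k=1$ and $x_1$ is spread;
- $k=2$, both points are flat, and $|x_1\pm x_2|\ge\beta$.

For $t\in\mathbb R^k$, put $w_X(t):=\sum_lt_la(x_l)$. Let $\mathcal M_X$ be the set of squarefree monomials of degree $d$ with at most one heavy variable. For $k=2$, there are no heavy variables.

**Definition 2.5.** Let $\Delta_X(t)$ be the Euclidean distance from $(w_X(t)_m)_{m\in\mathcal M_X}$ to the integer lattice, and set
$$\operatorname{LCD}(X):=\inf\{|t|:\ |t|\ge n^{0.9},\ \Delta_X(t)\le\alpha\}.$$
We call $X$ *unstructured* if it is admissible and $\operatorname{LCD}(X)\ge n^{0.7}/\varepsilon$.

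Admissibility gives $|\sum_lt_la(x_l^\flat)|^2\ge c|t|^2$. The monomials which are not squarefree contribute only $O(n^{-0.98}|t|^2)$ to the left side. Hence
$$\sum_{m\text{ squarefree, all variables light}}w_X(t)_m^2\ge c|t|^2.\tag{2.2}$$
The entries in this sum are at most $C|t|n^{-0.49d}$ in absolute value. So $\Delta_X(t)\ge c|t|$ for $|t|\le cn^{0.49d}$. It follows that
$$\operatorname{LCD}(X)\ge cn^{0.49d},\qquad \Delta_X(t)\ge c\min\{|t|,\alpha\}\quad\text{for }|t|<\operatorname{LCD}(X).\tag{2.3}$$

### 2.3 Anti-concentration

For $w\in\mathbb C^M$, let $\Phi(w):=\prod_m\varphi(w_m)$, where $\varphi(z):=\mathbb Ee^{iz\xi}$. Write $w\cdot w:=\sum_mw_m^2$.

**Lemma 2.6.** *Let $w=u+iv$ with $u,v\in\mathbb R^M$ and $|v|\le2\sqrt d$.*

*(a) We have $|\Phi(w)|\le C\exp\big(-c\inf_{c\le\lambda\le C}\operatorname{dist}(\lambda u,\mathbb Z^M)^2\big)$.*

*(b) If $\|w\|_\infty\le c$, then*
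$$|\Phi(w)-e^{-w\cdot w/2}|\le C\|w\|_\infty e^{-|u|^2/4},\qquad \Big|\frac{\Phi(w)+\Phi(-w)}2-e^{-w\cdot w/2}\Big|\le C\|w\|_\infty^2e^{-|u|^2/4}.$$

*Proof.* (a) Put $p_m:=1-|\varphi(u_m)|^2$. Since $\xi$ is centered, Cauchy–Schwarz gives $|\mathbb E\xi e^{iu_m\xi}|\le\sqrt{p_m}$. Expanding $e^{-v_m\xi}$, we get
$$|\varphi(w_m)|\le1-p_m/2+|v_m|\sqrt{p_m}+Cv_m^2\le\exp(-p_m/4+Cv_m^2).$$
If $\xi'$ is an independent copy of $\xi$, then
$$\sum_mp_m=\mathbb E\sum_m\big(1-\cos(u_m(\xi-\xi'))\big)\ge8\,\mathbb E\operatorname{dist}\big(u(\xi-\xi')/2\pi,\mathbb Z^M\big)^2 .$$
Now use $\Pr(c\le|\xi-\xi'|\le C)\ge c$.

(b) Taylor expansion of $\log\varphi$ gives $\Phi(\pm w)=\exp(-w\cdot w/2\pm z+z_\pm)$, where $|z|\le C\|w\|_\infty|w|^2$ and $|z_\pm|\le C\|w\|_\infty^2|w|^2$. Expand the exponential. The term linear in $z$ cancels in the average, and powers of $|w|$ are absorbed by the Gaussian factor. ∎

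**Lemma 2.7.** *Let $X$ be admissible, let $\rho\ge\varepsilon^2$, and suppose $\operatorname{LCD}(X)\ge n^{0.7}/\rho$. Put $U:=(f_1(x_l))_{l\le k}$.*

*(a) We have $\mathbb EK_\rho(U)\le C$. Consequently, for each fixed $A$,*
$$\Pr\big(\max_l|f(x_l)|\le A\rho\sqrt n\big)\le(C_A\rho)^{kn}.$$

*(b) If $X=(x)$ and $\rho=\varepsilon$, then*
$$\mathbb EK_\varepsilon(U)\le(1+Cn^{-0.49})\big(2\pi(1-h(x)^{2d})\big)^{-1/2}.$$

*Proof.* By Fourier inversion,
$$\mathbb EK_\rho(U)=(2\pi)^{-k}\int e^{-\rho^2|t|^2/2}\,\Phi(w_X(t))\,dt .$$
The range $|t|>n^{0.6}/\rho$ contributes at most $C\rho^{-k}e^{-n^{1.2}/4}$. On the remaining range, Lemma 2.6(a) and (2.3) bound the integrand by $Ce^{-c|t|^2}+Ce^{-c\alpha^2}$. Since $\log(1/\rho)\le2n\sqrt{\log n}$, the integral is bounded.

For the consequence in (a), apply Markov's inequality to $\exp(-\sum_l|f(x_l)|^2/2\rho^2)$. Its mean is $((2\pi\rho^2)^{k/2}\mathbb EK_\rho(U))^n$.

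For (b), the same bounds show that $|t|\ge cn^{0.49}$ contributes at most $e^{-n^{c}}$. Let $a'$ be the part of $a(x)$ indexed by monomials containing a light variable. Then $|a'|^2=1-h(x)^{2d}\ge\beta_0^2$ and $\|a'\|_\infty\le Cn^{-0.49}$. For $|t|\le cn^{0.49}$, use $|\Phi(ta(x))|\le|\Phi(ta')|$ and Lemma 2.6(b). ∎

### 2.4 Smoothed Kac–Rice integrands

Let $y\sim N(0,\varepsilon^2I_n)$ be independent of $f$. For a Borel set $A\subseteq\mathbb S$, which may depend on $f$, the area formula gives
$$\int_AK_\varepsilon(f(x))J(x)\,dx=\mathbb E_y\,\#\{x\in A:\ f(x)=y,\ J(x)\ne0\}\le2d^n.\tag{2.4}$$
The inequality is Bézout's theorem for the system $f(x)=y$, $|x|^2=1$. Also,
$$\Pr(|y|>n^{0.6}\varepsilon)\le e^{-n^{1.1}}.\tag{2.5}$$

Define
$$R(X):=\mathbb E\prod_{l\le k}K_\varepsilon(f(x_l))J(x_l).$$
Let $R_0(X)$ be its unsmoothed Gaussian counterpart. That is, for standard Gaussian coefficients, $R_0(X)$ is the density of $(f(x_l))_l$ at $0$, multiplied by the conditional mean of $\prod_lJ(x_l)$ given that all $f(x_l)$ vanish.

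For $k=1$, $R_0$ is the constant
$$q:=(d/2\pi)^{n/2}\,\mathbb E|\det G_n|,$$
where $G_n$ is a standard Gaussian $n\times n$ matrix. Since $\mathbb E|\det G_n|=\prod_{j\le n}\mathbb E\chi_j=2^{n/2}\Gamma(\frac{n+1}2)/\sqrt\pi$, we have
$$q\,|\mathbb S|=2d^{n/2}=:D.$$

**Proposition 2.8.** *There is a constant $\tau_0>0$ with the following property. If $X$ is unstructured and $\tau:=\max_l\|x_l\|_\infty\le\tau_0$, then*
$$R(X)\le R_0(X)\exp\big(C(n\tau^4+n^{0.6}\tau^2+n^{-0.6})\big).$$
*Uniformly over flat unstructured $x$, we have $R(x)=(1+o(1))q$, and*
$$\mathbb E\big[K_\varepsilon(f_1(x))\,|\partial_\theta f_1(x)|\big]\ge c\quad\text{for all unit vectors }\theta\perp x.\tag{2.6}$$

This is proved in Appendix A. The next two lemmas are proved in Appendix B.

**Lemma 2.9.** *We have $\displaystyle\iint_{|x_1\pm x_2|\ge\beta}R_0(x_1,x_2)\,dx_1\,dx_2\le(1+o(1))D^2$.*

**Lemma 2.10.** *If $x$ is unstructured and $0\le\rho\le1$, then*
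$$\mathbb E\Big[\mathbf 1_{\mathcal N}K_\varepsilon(f(x))\det\big(Df(x)Df(x)^T+\rho^2nI\big)^{1/2}\Big]\le q\,\big(1-h(x)^{2d}\big)^{-n/2}e^{C(\rho n+n^{0.8})}.$$

## 3 Proof of Theorem 1.1

Let $N':=2N$ be the number of zeros of $f$ on $\mathbb S$. We prove two statements.

**Proposition 3.1.** *There is an event $\mathcal E$ of probability at least $1-e^{-cn}$ on which all zeros of $f$ on $\mathbb S$ are nondegenerate, and $\mathbb E[N'\mathbf 1_{\mathcal E}]\le(1+o(1))D$.*

**Proposition 3.2.** *There is a random variable $Z\le N'$ with $\mathbb EZ=(1+o(1))D$ and $\mathbb EZ^2\le(1+o(1))D^2$.*

Together they imply Theorem 1.1. Indeed, $Z/D\to1$ in $L^2$, and so
$$\mathbb E\big[|N'/D-1|\mathbf 1_{\mathcal E}\big]\le\mathbb E\big[(N'/D-1)\mathbf 1_{\mathcal E}\big]+2\,\mathbb E(1-Z/D)_+\le o(1).$$

### 3.1 Rounding to integer vectors

**Lemma 3.3.** *Let $cn^{0.49d}\le T\le\varepsilon^{-2}$ and $\delta:=\alpha/T$. The set of admissible $k$-tuples with $T\le\operatorname{LCD}(X)<2T$ can be covered by at most $n^{-0.17n}\delta^{-kn}$ sets of diameter $C\delta$.*

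*Proof.* Given such an $X$, choose $t$ with $T\le|t|<2T$ and $\Delta_X(t)\le\alpha$. For each set $I$ of $d-1$ light indices, define the slice
$$z_I:=\sqrt{d!}\sum_lt_l\Big(\prod_{j\in I}x_{l,j}\Big)x_l\ \in\operatorname{span}X .$$
For $j\notin I$, the $j$th coordinate of $z_I$ is the entry of $w_X(t)$ at the squarefree monomial with support $I\cup\{j\}$. This monomial belongs to $\mathcal M_X$, and each monomial arises in at most $d$ ways.

Let $e_I$ be the distance from the restriction of $z_I$ to $I^c$ to the integer lattice. Then $\sum_Ie_I^2\le d\alpha^2$. On the other hand, $\sum_I|z_I|^2\ge cT^2$ by (2.2). Hence some $I$ satisfies $z_I\ne0$ and $e_I\le C\delta|z_I|$.

Round the coordinates of $z_I$ outside $I$ to the nearest integers. This gives an integer vector $\mathbf w$ supported on $I^c$, with
$$|\mathbf w|\le2|z_I|\le CTn^{-0.49(d-1)}.$$
A ball of radius $r$ in $\mathbb R^{n+1}$ contains at most $(C+Cr/\sqrt n)^{n+1}$ integer points. The number of possibilities for $\mathbf w$ is therefore at most
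$$(CTn^{-0.49d})^{n+1}\le(Cn^{-0.18}/\delta)^{n+1}.$$

The unit vector $z:=z_I/|z_I|$ lies within $C\delta$ of the span of $\mathbf w$ and the coordinate vectors indexed by $I$. This span has dimension at most $d$. So, given $\mathbf w$ and one of the at most $(n+1)^{d}$ sets $I$, there are at most $(C/\delta)^d$ possibilities for $z$, up to an error $C\delta$.

If $k=1$, then $x_1=\pm z$. If $k=2$, then $X$ is determined by $z$, a unit vector orthogonal to $z$, and two angles. Specifying these up to an error $\delta$ costs a factor $(C/\delta)^{n+3}$. In both cases, the total is at most
$$C^nn^{-0.18n}\delta^{-kn}(n/\delta)^{C}.$$
Since $1/\delta\le\varepsilon^{-2}=n^{o(n)}$, the lemma follows. ∎

**Proposition 3.4.** *There is an event $\Omega\subseteq\mathcal N$, of probability at least $1-2d^{-3n}$, on which every admissible $X$ with $\operatorname{LCD}(X)\le\varepsilon^{-2}$ satisfies*
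$$\max_l|f(x_l)|>\frac{\alpha\sqrt n}{\operatorname{LCD}(X)}.\tag{3.1}$$
*Moreover, the spread vectors which are not unstructured have $\sigma$-measure at most $n^{-n/10}$.*

*Proof.* Fix $k$ and $T$. In each nonempty cell of the cover from Lemma 3.3, choose an admissible representative $X'$ with $\operatorname{LCD}(X')\ge T\ge n^{0.7}/\delta$.

Suppose $\mathcal N$ holds and a tuple in this cell violates (3.1). Then $\max_l|f(x_l')|\le C\delta\sqrt n$. By Lemma 2.7(a) with $\rho=\delta$, this has probability at most $(C\delta)^{kn}$. The union bound over the cells gives $C^nn^{-0.17n}$. Summing over $k$ and the $O(n^2)$ dyadic values of $T$ gives at most $n^{-n/10}$.

For the last assertion, take $k=1$ and use the same cover. Each cell has $\sigma$-measure at most $(C\delta)^n$. ∎

In particular, on $\Omega$,
$$\text{every admissible }X\text{ with }\max_l|f(x_l)|\le n^{0.6}\varepsilon\text{ is unstructured.}\tag{3.2}$$

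### 3.2 Dealing with ill-conditioned solutions

Let $\Omega'$ be the intersection of $\Omega$ with the event of Lemma 2.4. An ill-conditioned zero forces $f$ to be small on a set of unexpectedly large measure. This rules such zeros out.

**Lemma 3.5.** *The probability that $\Omega'$ holds and some zero $x\in\mathbb S$ has $s_{\min}(Df(x))\le\varepsilon^{1/4}$ is at most $C^n\varepsilon^{1/4}$.*

*Proof.* Put $\rho:=\varepsilon^{1/2}$. Given such a zero, choose a unit vector $\theta\perp x$ with $|Df(x)\theta|\le\sqrt\rho$. In the chart at $x$, consider the cylinder
$$\{s\theta+u:\ |s|\le\sqrt\rho,\ u\perp x,\theta,\ |u|\le\rho\}.$$
By Taylor's theorem, $|f|\le C\rho\sqrt n$ on its image in $\mathbb S$. The unit ball of $\mathbb R^{n-1}$ has volume $|\mathbb S|/2\pi$, so this image has $\sigma$-measure at least $\rho^{n-1/2}/\pi$.

On $\Omega'$, every point of the image is spread. By (3.1), every such point has LCD at least $n^{0.7}/\rho$. However, Lemma 2.7(a) and Fubini's theorem give
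$$\mathbb E\,\sigma\{z\text{ spread}:\ \operatorname{LCD}(z)\ge n^{0.7}/\rho,\ |f(z)|\le C\rho\sqrt n\}\le(C\rho)^n.$$
Markov's inequality completes the proof. ∎

### 3.3 The upper bound

*Proof of Proposition 3.1.* Let $\mathcal E$ be the event that $\Omega'$ holds and every zero has $s_{\min}(Df(x))>\varepsilon^{1/4}$. Then $\Pr(\mathcal E)\ge1-e^{-cn}$.

Suppose $\mathcal E$ holds and $|y|\le n^{0.6}\varepsilon$. By Lemma 2.2, the zeros are $c\varepsilon^{1/4}/\sqrt n$-separated, and each lies within $Cn^{0.6}\varepsilon^{3/4}$ of a solution of $f=y$. So $f=y$ has at least $N'$ solutions. All of them are spread, and hence unstructured by (3.2). For almost every $y$ they are nondegenerate, by Sard's theorem. Thus (2.4) and (2.5) give
$$\mathbb E[N'\mathbf 1_{\mathcal E}]\le(1+o(1))\int_{x\text{ unstructured}}\mathbb E\big[\mathbf 1_{\mathcal N}K_\varepsilon(f(x))J(x)\big]\,dx .$$
We split the integral according to $\tau:=\|x\|_\infty$.

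*Case 1: $\tau\le n^{-0.49}$.* By Proposition 2.8, the contribution is at most $(1+o(1))D$.

*Case 2: $n^{-0.49}<\tau\le\tau_0$.* After decreasing $\tau_0$ if necessary, Proposition 2.8 bounds the integrand by $Cqe^{n\tau^2/4}$. By (2.1), the contribution is at most $CnD\exp(-n^{0.02}/4)=o(D)$.

*Case 3: $\tau>\tau_0$.* Here $h=h(x)\ge\tau_0$, so
$$1-h^{2d}\ge(1-h^2)(1+h^2)\ge|x^\flat|^2(1+\tau_0^2).$$
By Lemma 2.10 with $\rho=0$, the contribution is at most
$$De^{o(n)}(1+\tau_0^2)^{-n/2}\sum_{1\le|H|\le n^{0.98}}\int|x_{H^c}|^{-n}\,\mathbf 1\{|x_{H^c}|\ge\beta_0\}\,d\sigma(x),$$
where $H$ runs over the possible sets of heavy indices. There are $e^{o(n)}$ such sets. If $|H|=s$, then $|x_{H^c}|^2$ has the Beta$(\frac{n+1-s}2,\frac s2)$ distribution. The corresponding integral is therefore at most $(Cn)^{s/2+1}\beta_0^{-s-1}=e^{o(n)}$. So this case also contributes $o(D)$. ∎

**Remark 3.6.** On $\mathcal E$ there are at most $2d^n$ zeros, and all are unstructured. By Lemma 2.7(a), an additional independent equation vanishes at any given one of them with probability at most $C\varepsilon$. Hence $n+1$ equations have a real solution with probability at most $e^{-cn}+Cd^n\varepsilon$.

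### 3.4 Dealing with clusters of solutions

Proposition 2.8 does not apply to nearby pairs. We control these deterministically, after discarding a negligible fraction of the solutions.

Call $x\in\mathbb S$ *regular* if both of the following hold:

- $s_{\min}(Df(x))\ge n^{-2}$;
- for every $\rho\in(0,1]$, at most $C_2(\rho n+n^{0.9})$ singular values of $Df(x)$ are at most $\rho\sqrt n$.

**Lemma 3.7.** *If the constant $C_2$ is large enough, then uniformly over flat unstructured $x$,*
$$\mathbb E\big[\mathbf 1_{\mathcal N}\,\mathbf 1\{x\text{ is not regular}\}\,K_\varepsilon(f(x))J(x)\big]=o(q).$$

*Proof.* Let $c_i$ be the vector of cofactors of the $i$th row of $Df(x)$. It depends only on the other equations. Integrating over $f_i$ and using (2.6) and Lemma 2.7(a), we get
$$\mathbb E[K_\varepsilon(f(x))|c_i|]\le CR(x)\le Cq.$$
If $s_{\min}(Df(x))<n^{-2}$, then $J(x)\le n^{-2}\sum_i|c_i|$. This event therefore contributes $O(q/n)$.

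It remains to consider, for dyadic $\rho\in[n^{-3},1]$, the event that more than $L:=\frac12C_2(\rho n+n^{0.9})$ singular values are at most $\rho\sqrt n$. On this event,
$$J(x)\le2^{-L/2}\det\big(Df(x)Df(x)^T+\rho^2nI\big)^{1/2}.$$
By Lemma 2.10, it contributes at most $qe^{-n^{0.9}}$ if $C_2$ is large. Sum over the $O(\log n)$ values of $\rho$. ∎

**Lemma 3.8.** *There is a constant $\beta>0$ such that on $\mathcal N$, for every $y\in\mathbb R^n$, every ball of radius $\beta$ contains at most $d^{n/4}$ regular solutions of $f=y$.*

*Proof.* Let $x_0$ be a regular solution and let $\rho\le2\beta$. Let $E\subseteq x_0^\perp$ be spanned by the right singular vectors of $Df(x_0)$ with singular value at most $8C_1\rho\sqrt n$.

Suppose $x,x'\in\mathbb S\cap B(x_0,\rho)$ are solutions, and put $v:=x-x'$. Since $f(x)=f(x')$ and $\langle v,x+x'\rangle=0$, we have
$$|\nabla f(x_0)v|\le C_1\rho\sqrt n\,|v|,\qquad|\langle v,x_0\rangle|\le\rho|v|.$$
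So the component of $v$ in $x_0^\perp$ has image of norm at most $2C_1\rho\sqrt n|v|$ under $Df(x_0)$. For small $\beta$, it follows that $|P_Ev|\ge|v|/2$.

By a volume comparison in $E$, any $\rho/2$-separated set of solutions in $B(x_0,\rho)$ has at most $9^{\dim E}$ elements. The regular solutions in $B(x_0,\rho)$ are therefore covered by at most $\exp(C(\rho n+n^{0.9}))$ balls of radius $\rho/2$ centered at regular solutions.

Iterate this, starting from $\rho=2\beta$. After $O(\log n)$ steps we have $8C_1\rho\sqrt n<n^{-2}$. Then $E=\{0\}$, and each ball contains only one solution. The total is at most $\exp(C\beta n+Cn^{0.9}\log n)$, where $C$ does not depend on $\beta$. Take $\beta$ small. ∎

### 3.5 The lower bound

*Proof of Proposition 3.2.* Let $G$ be the deterministic set of flat unstructured points. By (2.1) and Proposition 3.4, $\sigma(G)=1-o(1)$. Define
$$A:=\{x\in G:\ x\text{ is regular},\ |f(x)|\le n^{0.6}\varepsilon\},\qquad Z:=\mathbf 1_\Omega\int_AK_\varepsilon(f(x))J(x)\,dx .$$
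Suppose $\Omega$ holds and $|y|\le n^{0.6}\varepsilon$. By Lemma 2.2, the regular solutions of $f=y$ are $cn^{-2.5}$-separated, and each lies within $Cn^{2.6}\varepsilon$ of a zero of $f$. Hence $Z\le N'$ by (2.4).

*The first moment.* By Proposition 2.8,
$$\mathbb E\int_GK_\varepsilon(f(x))J(x)\,dx=(1+o(1))D.$$
By (2.4), inserting $\mathbf 1_\Omega$ costs at most $2d^n\Pr(\Omega^c)=o(1)$. By (2.4) and (2.5), imposing $|f(x)|\le n^{0.6}\varepsilon$ also costs $o(1)$. By Lemma 3.7, imposing regularity costs $o(D)$. Thus $\mathbb EZ=(1+o(1))D$.

*The second moment.* Write $Z^2$ as an integral over $A\times A$. By (2.4) and Lemma 3.8, the pairs with $\min_\pm|x_1\pm x_2|<\beta$ contribute at most $2d^{n/4}Z$.

All other pairs are admissible, and on $\Omega$ they are unstructured by (3.2). Proposition 2.8 with $\tau\le n^{-0.49}$ and Lemma 2.9 now give
$$\mathbb EZ^2\le2d^{n/4}\,\mathbb EZ+\iint_{X\text{ unstructured}}R(X)\,dx_1\,dx_2\le(1+o(1))D^2.\qquad∎$$

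## Appendix A. Proof of Proposition 2.8

Let $U:=(f_1(x_l))_{l\le k}$. We use two finite measures on $\prod_lx_l^\perp$.

- The measure $\mu$ is the law of the tangential gradients of $f_1$ at the points $x_l$, weighted by $K_\varepsilon(U)$.
- The measure $\gamma$ is, for Gaussian coefficients, the conditional law of these gradients given $U=0$, multiplied by the density of $U$ at $0$.

Then $R(X)$ and $R_0(X)$ are the integrals of $\prod_l|\det A_l|$ against $\mu^{\otimes n}$ and $\gamma^{\otimes n}$. Here the rows of $A_l$ are the $n$ gradients at $x_l$.

For unit vectors $\theta_l\perp x_l$, put $a_l:=a(x_l)$ and $b_l:=\partial_{\theta_l}a(x_l)$. Let $V_l$ be the component of the $l$th gradient along $\theta_l$.

For each $l$, the Gram matrix of $(a_1,\dots,a_k,b_l)$ is bounded below by $cI$. This is immediate for $k=1$. For $k=2$ and $r:=\langle x_1,x_2\rangle$, we have $|r|\le1-\beta^2/2$, and
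$$\operatorname{dist}(b_1,\operatorname{span}\{a_1,a_2\})^2=d-\frac{d^2r^{2d-2}\langle\theta_1,x_2\rangle^2}{1-r^{2d}}\ge d\Big(1-\frac{d\,r^{2d-2}}{1+r^2+\dots+r^{2d-2}}\Big)\ge c .$$
Hence, after normalizing $\gamma$, each gradient is a centered Gaussian vector with covariance between $cI$ and $dI$. In particular,
$$c\le\gamma\Big(\prod_l|V_l|\Big)\le C.\tag{A.1}$$

**Lemma A.1.** *Under the hypotheses of Proposition 2.8, with $\omega:=\max_l\|\theta_l\|_\infty$,*
$$(\mu-\gamma)\Big(\prod_l|V_l|\Big)\le C(\tau^4+\tau^2\omega^2+\alpha^{-2}).$$
*For $k=1$, the same bound holds for the absolute value of the left side.*

*Proof.* All entries of the $a_l$ and $b_l$ are at most $\kappa:=C\tau(\tau+\omega)$ in absolute value. Put $L:=c\min\{1/\kappa,\alpha\}$ and $B:=c'L$, where $c$ and $c'$ are small constants. Choose $\tau_0$ so that $B\ge1$. We show that the error is $O(L^{-2})$.

*Step 1: one-sided approximation.* Let $g(v):=|v|/\cosh v$. This function is integrable and $g''$ is a finite signed measure. We use the following instance of classical one-sided approximation. There are even functions $g_-\le g\le g_+$ with
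$$\operatorname{supp}\widehat g_\pm\subseteq[-B,B],\qquad|\widehat g_\pm(s)|\le\frac C{1+s^2},\qquad\int(g_+-g_-)\le\frac C{B^2}.$$

To construct them, take an even Schwartz function $\psi$ with $\int\psi=1$ and $\operatorname{supp}\widehat\psi\subseteq[-1,1]$. There is a rapidly decaying $p$ with $p''=\psi-\delta_0$. Choose an even integrable $P\ge|p|$ with $\operatorname{supp}\widehat P\subseteq[-1,1]$. For example, a large multiple of the sum of the translates by $\pm1$ of $\sin^2(v/2)/v^2$ will do.

Set $\psi_B(v):=B\psi(Bv)$, $p_B(v):=p(Bv)/B$ and $P_B(v):=P(Bv)/B$. Since $g*\psi_B-g=g''*p_B$, the functions
$$g_\pm:=g*\psi_B\pm|g''|*P_B$$
have the required properties.

Put $W_\pm:=\prod_lg_\pm(V_l)\cosh V_l$. Then $\prod_l|V_l|\le W_+$, and for $k=1$ also $W_-\le|V_1|$. The functions $g_\pm$ are bounded and each $V_l$ is a nondegenerate Gaussian under $\gamma$. Therefore
$$\gamma(W_\pm)=\gamma\Big(\prod_l|V_l|\Big)+O(B^{-2}).$$
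It remains to compare $\mu(W_\pm)$ with $\gamma(W_\pm)$.

*Step 2: Fourier inversion.* For $\zeta\in\{\pm1\}^k$, write
$$w:=\sum_lt_la_l+\sum_l(s_l+i\zeta_l)b_l,\qquad u:=\Re w.$$
Then
$$\mu(W_\pm)=(2\pi)^{-2k}\,2^{-k}\sum_\zeta\iint e^{-\varepsilon^2|t|^2/2}\,\Phi(w)\prod_l\widehat g_\pm(s_l)\,dt\,ds.$$
The same formula gives $\gamma(W_\pm)$ if we replace $e^{-\varepsilon^2|t|^2/2}\Phi(w)$ by $e^{-w\cdot w/2}$. By the symmetry $(t,s,\zeta)\mapsto-(t,s,\zeta)$, we may replace $\Phi$ by its even part.

Consider first $L<|t|\le n^{0.6}/\varepsilon$. Since $|s_l|\le c'L$, (2.3) gives, for $c\le\lambda\le C$,
$$\operatorname{dist}(\lambda u,\mathbb Z^M)\ge\Delta_X(\lambda t)-C|s|\ge c\min\{|t|,\alpha\}.$$
By Lemma 2.6(a), this range contributes at most $Ce^{-cL^2}+(n/\varepsilon)^ke^{-c\alpha^2}=O(L^{-2})$. The range $|t|>n^{0.6}/\varepsilon$ contributes at most $C\varepsilon^{-k}e^{-n^{1.2}/4}$. The Gaussian integral over $|t|>L$ is also $O(L^{-2})$, because $|u|\ge c|t|$ there.

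For $|t|\le L$, dropping the factor $e^{-\varepsilon^2|t|^2/2}$ has a negligible effect. In this range $\|w\|_\infty\le c$, and
$$\|w\|_\infty\le C\kappa(1+|t|+|s|)\le C\kappa(1+|u|+|s|).$$
By Lemma 2.6(b), the difference between the two integrals is at most
$$C\kappa^2\iint\frac{1+|s|^2}{\prod_l(1+s_l^2)}\,e^{-|u|^2/8}\,dt\,ds.$$
For $k=1$, the last integral is bounded, by the lower bound on the Gram matrix. For $k=2$, bound the fraction by $(1+s_1^2)^{-1}+(1+s_2^2)^{-1}$. In the term involving $s_l$, integrate first over $t$ and the other $s$-variable, and use the Gram bound again. The integral is bounded in this case too. ∎

Lemma A.1 and (A.1) prove (2.6).

*Replacing the equations.* Let $I_j$ be the integral of $\prod_l|\det A_l|$ when $j$ rows are distributed according to $\gamma$ and $n-j$ rows according to $\mu$. Thus $I_0=R(X)$ and $I_n=R_0(X)$.

To compare $I_j$ with $I_{j+1}$, expand along the row being replaced. Then $|\det A_l|=|c_l||V_l|$, where $c_l$ is the cofactor vector of the other rows and $\theta_l:=c_l/|c_l|$. Let $\langle\omega^2\rangle_j$ be the average of $\omega^2$ over the other $n-1$ rows, with weight $\prod_l|c_l|$. By Lemma A.1 and (A.1),
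$$I_j\le I_{j+1}\Big(1+C\big(\tau^4+\tau^2\langle\omega^2\rangle_j+\alpha^{-2}\big)\Big).\tag{A.2}$$
For $k=1$, the corresponding lower bound holds as well.

**Claim A.2.** *If $j\ge\sqrt n$, then $\langle\omega^2\rangle_j\le2n^{-0.4}$.*

*Proof.* Condition on the other rows distributed according to $\mu$. We may assume that they are linearly independent at each $x_l$, since otherwise the weight vanishes. Let $E_l$ be their $(j+1)$-dimensional orthogonal complement in $x_l^\perp$.

The projections to $E_l$ of the $j$ Gaussian rows are i.i.d., with a covariance $\Sigma_l$ between $cI$ and $dI$. Taking their cross product, we see that $c_l$ is a deterministic multiple of $Y_l\,\Sigma_l^{-1/2}u_l$. Here $u_l$ is uniform on the unit sphere of $E_l$, and $Y_l$ is distributed as $\prod_{i=2}^{j+1}\chi_i/\sqrt i$ with independent factors.

By the cap bound in $E_l$,
$$\Pr(\omega>n^{-0.2})\le Cn\,e^{-cjn^{-0.4}}\le e^{-cn^{0.1}}.$$
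The moments of $\chi_i$ give $\mathbb EY_l^4\le n^C$ and $\mathbb EY_l^{-1}\le n^C$. The second bound and Markov's inequality give $\mathbb E\prod_lY_l\ge n^{-C}$. The first bound and Hölder's inequality give
$$\mathbb E\Big[\mathbf 1\{\omega>n^{-0.2}\}\prod_lY_l\Big]\le n^Ce^{-cn^{0.1}}.$$
Since $|\Sigma_l^{-1/2}u_l|$ lies between two positive constants, the claim follows. ∎

For $j<\sqrt n$, use $\omega\le1$. Multiplying (A.2) over $j$ gives the upper bound in Proposition 2.8. For flat $x$, the errors sum to $o(1)$, so the two-sided comparison gives $R(x)=(1+o(1))q$. ∎

## Appendix B. Two determinant estimates

*Proof of Lemma 2.9.* This is a Gaussian computation of the kind performed in [15, 18]. Let $r:=\langle x_1,x_2\rangle$. The density of $(f(x_1),f(x_2))$ at $0$ is $(2\pi)^{-n}(1-r^{2d})^{-n/2}$.

In each tangent space, take as first basis vector the direction lying in $\operatorname{span}\{x_1,x_2\}$. Complete both bases by the same orthonormal basis of $\{x_1,x_2\}^\perp$. Conditionally on $f(x_1)=f(x_2)=0$, the pairs of corresponding columns of $Df(x_1)/\sqrt d$ and $Df(x_2)/\sqrt d$ are independent. The entries of the first columns have variance at most $1$. Every later pair consists of standard Gaussian vectors $g,g'$ with correlation $r^{d-1}$.

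Write each determinant as the product of the distances from each column to the span of the previous ones. The first columns contribute at most $n\le(1+C/n)(\mathbb E\chi_n)^2$.

Given the previous columns, a later pair contributes $\mathbb E|Pg||P'g'|$, where $P,P'$ are orthogonal projections of the same rank $m$. Both factors are even functions, so their Hermite expansions have no linear term. Hence
$$\mathbb E|Pg||P'g'|\le(\mathbb E\chi_m)^2+r^{2d-2}\operatorname{Var}\chi_m\le(\mathbb E\chi_m)^2(1+Cr^2/m).$$
Multiplying these bounds gives
$$R_0(x_1,x_2)\le(1+C/n)\,n^{Cr^2}(1-r^{2d})^{-n/2}q^2.$$

For $|r|\le n^{-0.3}$, this is at most $(1+o(1))q^2$. The overlap of two independent uniform points has density at most $C\sqrt n(1-r^2)^{n/2-1}$, and $1-r^{2d}\ge(1-r^2)(1+r^2)$. So the range $n^{-0.3}<|r|\le1-\beta^2/2$ contributes at most $n^C(1+n^{-0.6})^{-n/2}D^2=o(D^2)$. ∎

*Proof of Lemma 2.10.* Put $m_0:=\mathbb EK_\varepsilon(f_1(x))$. Let $\widetilde{\mathbb E}$ denote expectation under the probability measure with density $m_0^{-n}K_\varepsilon(f(x))$. Under this measure the rows $r_1,\dots,r_n$ of $A:=Df(x)$ are still i.i.d.

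Put $\lambda:=\rho^2n$ and $d':=(1+n^{-0.2})d$. We have
$$\det(AA^T+\lambda I)=\sum_{H\subseteq[n]}\lambda^{n-|H|}\operatorname{vol}(r_i:i\in H)^2.$$
On $\mathcal N$, the AM–GM inequality gives, for $|H|=j\geq 1$,
$$\prod_{i\in H}|r_i|^2\le(d'n^2/j)^j\le(d'n)^je^{n-j}.$$
The normalized rows $r_i/|r_i|$, taken to be $0$ if $r_i=0$, have a second moment matrix $\Sigma$ of trace at most $1$. Write $e_j(\Sigma)$ for the $j$th elementary symmetric function of its eigenvalues. By the Cauchy–Binet formula and Maclaurin's inequality,
$$\widetilde{\mathbb E}\operatorname{vol}(r_i/|r_i|:i\in H)^2=j!\,e_j(\Sigma)\le\frac{n!}{(n-j)!\,n^j}.$$
Summing over $H$, with $m=n-|H|$, we obtain
$$\widetilde{\mathbb E}\big[\mathbf 1_{\mathcal N}\det(AA^T+\lambda I)\big]\le n!\,(d')^n\sum_{m\ge0}\frac{(e\lambda n)^m}{(m!)^2}\le n!\,d^ne^{C(\rho n+n^{0.8})}.$$
By Cauchy–Schwarz, the expectation in the lemma is at most $m_0^n$ times the square root of this bound. Finally, apply Lemma 2.7(b) to $m_0$ and use $\mathbb E|\det G_n|=\prod_{j\le n}\mathbb E\chi_j\ge n^{-C}\sqrt{n!}$. ∎
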